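# Every stack of $n$ burnt pancakes can be sorted with $3n/2+o(n)$ flips

Claude

*Autonomous unpublished manuscript*

## I Introduction

In 1979, Gates and Papadimitriou [1] showed that $g(n)$, the number of flips needed by the worst stack of $n$ burnt pancakes, lies between $3n/2-1$ and $2n+3$. For unburnt pancakes they bounded the corresponding number $f(n)$ by $(5n+5)/3$.

In 1995, Cohen and Blum [2] obtained $3n/2\le g(n)\le 2n-2$ for $n\ge10$. They conjectured that the worst stack is $-I_n=[-1\ {-2}\ \ldots\ {-n}]$.

In 1997, Heydari and Sudborough [3] sorted $-I_n$ with $3(n+1)/2$ flips for $n\equiv3\pmod 4$, $n\ge23$.

In 2009, Chitturi et al. [4] proved $f(n)\le 18n/11+O(1)$.

In 2011, Cibulka [5] proved $g(-I_n)\ge\lceil 3n/2\rceil+1$ for $n>1$, and $g(n)\le 2n-6$ for $n\ge16$. He refuted the conjecture of Cohen and Blum at $n=15$. He also bounded the average number of flips, and conjectured that it is $n+\Theta(n/\log n)$ for burnt pancakes.

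In 2016, Pierre [6] found every value of $g(-I_n)$, namely $\lceil 3n/2\rceil+1$ as soon as $n\ge23$. In 2026, Jäger and Oijid [7] gave other optimal sequences for $n\equiv1\pmod4$.

These exact values concern a single stack. For arbitrary stacks, to our knowledge, the coefficient 2 has not been lowered since 1979. This paper extends Pierre's bound, up to a lower order term, to all stacks:
$$g(n)=\frac{3n}{2}+O\!\left(\frac{n}{(\log n)^{1/4}}\right).$$
So the conjecture of Cohen and Blum is asymptotically true. The method gives four bounds.

| | previous upper bound | this paper |
|---|---|---|
| burnt, worst stack | $2n-6$ | $3n/2+o(n)$, optimal |
| unburnt, worst stack | $18n/11+O(1)$ | $3n/2+o(n)$ |
| burnt, average | $7n/4+O(1)$ | $n+o(n)$, optimal |
| unburnt, average | $17n/12+O(1)$ | $n+o(n)$, optimal |

Here "optimal" refers to the leading term.

Section II describes a stack by its contacts and defines a distance between partly specified stacks.

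Section III shows that many independent changes of contacts cost about one flip each.

Section IV plans the sorting of any stack with at most $n/2$ temporary contacts.

Section V turns such a plan into flips.

Section VI applies section V to a random stack.

Section VII collects the results, and section VIII is the bibliography.

## II The burnt pancakes problem: contacts, layouts and random stacks

Stacks are written from the top down. If $X$ is a segment of a stack, $\bar X$ is this segment turned upside down, so a flip changes $XY$ into $\bar XY$. Let $d(S,S')$ be the least number of flips leading from $S$ to $S'$. Then $g(S)=d(S,I_n)$, where $I_n=[1\ 2\ \ldots\ n]$. Logarithms are in base 2, and the constants in $O(\cdot)$ are absolute.

### IIa Stacks with few different contacts are close

Each pancake has two *faces*. Let $P$ be the set of the $n$ pairs formed by the two faces of a pancake. A *contact* is a pair of faces of two different pancakes. Let $c(S)$ be the set of the $n-1$ contacts between faces which touch in $S$. The graph $P\cup c(S)$ is a path through all the faces, and it determines $S$ up to a flip of the whole stack. This is essentially the language of the breakpoint graph of Bafna and Pevzner [8], used for burnt pancakes in [9].

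Suppose that all but $t$ contacts of $S$ belong to $c(S')$. Then $S$ consists of $t+1$ segments which also appear in $S'$, possibly upside down. Working from the bottom, three flips put each of them in place. Hence
$$d(S,S')\le 3(t+1).\tag{1}$$

### IIb A distance $W$ between layouts

A *layout* is a set $F$ of disjoint contacts such that $P\cup F$ has no cycle. The components of $P\cup F$ are its *pieces*. Their end faces are the *free* faces. A *stack on $F$* is a stack $S$ with $F\subset c(S)$, and its other contacts are called *extra*. If $F$ has $K$ pieces, there are $2^KK!$ stacks on $F$.

Let $W(F,F')$ be the least value of $\mathbb E\,d(S,S')$ over all random pairs $(S,S')$ in which $S$ is uniform among the stacks on $F$ and $S'$ is uniform among the stacks on $F'$. This is the usual transportation distance. It satisfies the triangle inequality, since two such pairs can be glued along a common term. Only two stacks lie on $c(S)$, so
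$$g(S)\le W(c(S),c(I_n))+2 .$$

Let $F'$ be obtained from $F$ by one more contact, joining pieces $X$ and $Y$. In a uniform stack on $F$, take $Y$ out and insert it against $X$ as this contact requires. The result is a uniform stack on $F'$, and at most 3 contacts were lost. So $W(F,F')\le12$ by (1). For any two layouts, passing through $F\cap F'$ gives
$$W(F,F')\le 12\,|F\,\triangle\,F'|.\tag{2}$$

### IIc Layouts with the same free faces

Suppose that $F$ and $F'$ have the same $2K$ free faces, and let $M$ be a uniform perfect matching of these faces. The graph $P\cup F\cup M$ is a union of cycles. Revealing $M$ one pair at a time shows that their expected number is $\sum_{i\le K}1/(2i-1)=O(\log n)$.

Open each cycle at a random pair of $M$, and pile up the resulting paths in a random order and with random orientations. This construction is invariant under permuting and turning over the pieces of $F$, so it gives a uniform stack $S$ on $F$. Build $S'$ on $F'$ in the same way, from the same $M$. This proves:

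**(3)** *There are uniform stacks $S$ on $F$ and $S'$ on $F'$ whose sets of extra contacts differ by $O(\log n)$ elements on average.*

## III Routes: one flip for each removed contact

### IIIa Gates and routes

A *gate* is a piece, read in a chosen direction and divided into nonempty segments $YZ$ or $YJZ$. There are three kinds. The table shows their flips when the piece lies *upright*, i.e. in its reading direction, between $U$ and $V$.

| gate | flips | entry | exit |
|---|---|---|---|
| plain | $UYZV\to\bar Y\bar UZV$ | top of $Z$ | bottom of $Y$ |
| turn | $UYJZV\to\bar J\bar Y\bar UZV\to J\bar Y\bar UZV$ | top of $Z$ | top of $J$ |
| lift | $UYJZV\to\bar Y\bar UJZV\to\bar JUYZV$ | top of $J$ | bottom of $J$ |

In each case the former top face comes against the entry, and the exit comes on top.

To *apply* a gate to a layout is to remove the contacts between its segments. In addition, a turn joins the bottom faces of $Y$ and $J$, and a lift joins $Y$ to $Z$. The *weight* of a gate is the number of contacts it removes, which is also its number of flips.

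A *route* is a sequence of gates. To apply it is to apply its gates and to join the exit of each one to the entry of the next. This section proves:

**(4)** *Let $m$ routes, each of at most $k$ gates, have all their gates on distinct pieces of a layout $F$. Let $w$ be their total weight and $F'$ the layout obtained by applying them. Then*
$$W(F,F')\le w+O(m)+2^{O(k^2)}\log n .$$

The *shape* of a route is its length together with the places of its lifts. There are fewer than $2^{k+1}$ shapes, and they can be treated one after another. So we assume that all routes have the same shape, of length $k$.

We make two changes, which alter $W(F,F')$ by $O(m)$ because of (2). If a route starts with a lift, we replace this lift by the plain gate with segments $YJ$ and $Z$, which has the same exit. We also *close* each route by joining its last exit to its first entry.

Let $j\ge1$ be the number of gates of a route which are not lifts. Call them its *main* gates. A closed route joins the upper part of each main gate, through the lifted segments, to the lower part of the next main gate, cyclically. So applying any set $A$ of closed routes gives a layout $F_A$ with the same free faces as $F$.

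If $S$ is a stack on $F$, let $S_A$ be the stack on $F_A$ with the same extra contacts and the same top face, when such a stack exists.

### IIIb Families of parallel routes

Let $t=2jk$. A *family* in a stack is a list of $t$ routes together with $k$ disjoint segments made of whole pieces, called *tracks*. The $i$-th track, read in a suitable direction, must contain the $i$-th gates of routes $1,2,\ldots,t$, upright and in this order.

Suppose that $S_A$ exists and contains a family $\Phi$ of routes outside $A$. We show that $S_{A\cup\Phi}$ exists and that
$$d(S_A,S_{A\cup\Phi})\le \text{weight}(\Phi)+O(t).\tag{5}$$

Let $H_1,\ldots,H_j$ be the tracks of the main gates, in the order of the routes. Apply $\Phi$ and follow the path which starts at the top of $H_i$. At each of the $t$ routes it passes to the next track, cyclically. Since $j$ divides $t$, it ends at the bottom of $H_i$. These $j$ paths cover the main tracks and the lifted segments. Each track of lifts also remains a path with the same ends. So $S_{A\cup\Phi}$ exists.

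To reach it, split $H_i$ into $H_i'$, which holds the gates of the first $t/2$ routes, and $H_i''$, which holds the others. By (1), $O(k)$ flips produce a stack beginning with
$$H_1'\,H_j''\;H_2'\,H_{j-1}''\;\cdots\;H_j'\,H_1''$$
followed by the tracks of lifts, all upright. We now perform routes $t/2$ and $t/2+1$, then routes $t/2-1$ and $t/2+2$, and so on.

For each pair, mark the contact just above the segment $Z$ of each main gate. The marks divide the stack as $X_0L_1X_1\cdots L_jX_j$. The first route flips above $L_1,\ldots,L_j$, and the second flips below $L_j,\ldots,L_1$. E.g. for $j=2$,
$$X_0L_1X_1L_2X_2\to\bar X_0L_1X_1L_2X_2\to\bar X_1\bar L_1X_0L_2X_2\to\bar L_2\bar X_0L_1X_1X_2\to\bar L_1X_0L_2X_1X_2 .$$

In general, put $U_1=\bar X_0$ and $U_{i+1}=\overline{U_iL_iX_i}$. Put also $V_j=X_j$ and $V_{i-1}=L_iX_{i-1}V_i$. By induction, the flip above $L_i$ gives $U_iL_iX_i\cdots L_jX_j$, and the flip below $L_i$ gives $\bar L_i\bar U_iV_i$. So each main gate is upright when it is needed, and the pair ends with
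$$\bar L_1\,X_0\,L_2\,X_1\cdots L_j\,X_{j-1}\,X_j .$$

The second flip of a turn only alters the end of the segment which has just come on top. A lift lengthens this end with pancakes taken from $X_j$, which stays upright. So neither disturbs the computation. The unused gates of $\Phi$ lie in the $X_i$, which keep their order and orientation, so the next pair can proceed.

The final stack has all the contacts of $S_{A\cup\Phi}$, except one for each route and $O(k)$ due to the initial rearrangement. By (1), this proves (5).

### IIIc A random stack contains a family

Put $q=3k^38^k$ and $N=(2q^2)^k=2^{O(k^2)}$. Fix a set $A$ which leaves out at least $m/k$ routes. We bound the probability that a uniform stack on $F_A$ contains no family of routes outside $A$.

Generate this stack by giving each piece an independent uniform position in $[0,1)$ and an independent random orientation. Divide $[0,1)$ into $q$ coarse intervals, and each of them into $q$ fine intervals. The *address* of a route records three data for each of its gates:

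- whether the gate is upright;
- its coarse interval;
- the rank of its fine interval inside the coarse one, counted downwards if the gate is upright and upwards otherwise.

The routes outside $A$ use distinct pieces. So their addresses are independent and uniform among $N$ values.

A *diagonal* is a maximal set of addresses which differ only by adding the same integer to all $k$ ranks. For given orientations and coarse intervals there are at most $kq^{k-1}$ diagonals. If the coarse intervals are distinct, $t$ occupied addresses on one diagonal give a family, with the coarse intervals as tracks.

So if there is no family, the proportion of occupied addresses is at most
$$k^2/q+tk/q\le 8^{-k},$$
where the first term counts the addresses with a repeated coarse interval. There are at most $2^N$ sets of addresses of this size. Hence the probability of having no family is at most $2^N(8^{-k})^{m/k}=2^N8^{-m}$.

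### IIId Combination of families

If $m<N$, then (4) follows from (2). Otherwise take $S$ and $S'$ as in (3), where $F'$ is obtained by applying all the closed routes.

For each $A$, the map $S\mapsto S_A$ is injective where it is defined, and $F$ and $F_A$ carry equally many stacks. So IIIc also bounds the probability that $S_A$ exists and has no family of routes outside $A$. Summing over the at most $2^m$ sets $A$, the probability that this happens for some $A$ leaving out at least $m/k$ routes is at most $2^m2^N8^{-m}\le2^{-m}$.

Outside this event, we start from $A=\emptyset$ and add families until fewer than $m/k$ routes remain. By (5), this costs $w+O(m)$ flips. The stack reached differs from $S'$ by $O(m)$ contacts of the remaining routes and by the extra contacts counted in (3). We finish with (1).

In the exceptional event we use (1) directly, which adds $O(km2^{-m})$ to the expectation. This proves (4).

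## IV Plans with at most $n/2$ temporary contacts

From now on $n$ is large, and
$$\ell=\lfloor(\log n)^{1/4}\rfloor,\qquad h=\lfloor\ell^{7/2}\rfloor .$$
Note that $2^{o(\ell^4)}=n^{o(1)}$. In particular $4^h=n^{o(1)}$.

The sequences of [3] and [6] remove the contacts of $-I_n$ and about $n/2$ temporary contacts. We aim at the same count for any stack.

### IVa Moves, plans and bridges

Divide $I_n$ into *sectors* of $\ell$ consecutive pancakes, the last one possibly smaller. The two end faces of a sector are its *rims*. Let $D$ be the set of the contacts of $I_n$ inside sectors. Every face other than a rim belongs to exactly one contact of $D$.

Let $R$ be a layout which is disjoint from $D$ and leaves all rims free. A *frame* is a layout contained in $R\cup D$.

A *move* adds to the frame a missing contact $\{u,z\}$ of $D$, after removing the contacts of $R$ at $u$ and $z$, if there are any. It has one *port* on each side:

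- if a contact $\{u,a\}$ is removed, the port is $a$, and we say that $a$ is *born*;
- if $u$ was free, the port is $u$, and we say that $u$ *dies*.

The same holds on the side of $z$. Thus a move is a path of at most three contacts between its two ports. It is *directed* by calling one port its entry and the other its exit.

We use two kinds of moves, neither of which creates a cycle. In a *crossing* move, $u$ and $z$ lie in different pieces, and either direction is allowed. A *local* move applies a turn or a lift, and it has the entry and exit of that gate. We also allow *cuts*, which just remove a contact of $R$. No face is said to be born in a cut.

A *plan* leads from the frame $R$ to the frame $D$ by rounds of directed moves, with cuts between the rounds. It comes with a set $T$ of disjoint pairs of faces, called *bridges*. We require three conditions.

**(a)** There are $n^{o(1)}$ rounds. The moves of a round share no face, and they can be made in any order without changing their kind. No piece of a frame ever has more than $5\ell^2$ pancakes.

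**(b)** The two faces of a bridge are either both free in $R$, or born in the same round, one as an entry and the other as an exit. They die in the same round, again one as an entry and the other as an exit.

**(c)** In the multigraph $G=P\cup R\cup D\cup T$, no cycle of length at most $h$ contains a bridge.

The *defect* of the plan is the number of cuts plus the number of ports which are on no bridge.

Let $S$ have no contact in common with $I_n$. Obtain $R$ from $c(S)$ by removing the contacts at rims and every $\ell$-th contact of $S$, which makes $O(n/\ell)$ removals in all. The rest of this section proves:

**(6)** *There is a plan from $R$ with defect $O(n/\ell)$, with at most $n/2$ bridges, and in which all faces of bridges are born in moves.*

### IVb First stage: separating the sectors by crossing moves

Call a piece *active* if some missing contact of $D$ has exactly one face in it. An inactive piece is a union of sectors. Rims are always free and a piece has only two free faces, so an inactive piece is a single sector.

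The active pieces therefore cover a union of sectors, say $s$ of them. They contain $2s$ free rims, so their number $K$ is at least $s$. Hence they hold at most $\ell K$ pancakes, and at least $K/2$ of them are *short*, i.e. have at most $2\ell$ pancakes.

A round consists of a maximal set of crossing moves on pairwise different pieces, each move involving a short piece. After the round we cut every piece which has more than $4\ell^2$ pancakes. Such a piece has at most $4\ell^2+2\ell$ pancakes, and among any $\ell$ consecutive contacts one belongs to $R$. So we can cut it into two parts of at most $3\ell^2$ pancakes.

By maximality, each short active piece is used in the round or is joined to a used piece by a missing contact. A piece has at most $8\ell^2$ faces, so the round has $\Omega(K/\ell^2)$ moves. At most $\ell K$ contacts of $D$ are missing in active pieces, and inactive pieces are never touched. So after $O(\ell^3\log n)$ rounds every piece is a sector.

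To count the cuts, give a piece of $p$ pancakes the potential $\max(0,p-3\ell^2)$. The total potential starts at 0. A move raises it by at most $2\ell$, because one of its pieces is short. A cut lowers it by at least $\ell^2$. There are fewer than $n$ moves, hence at most $2n/\ell$ cuts.

At the end of this stage only the rims are free. So every face born in this stage has also died in it.

### IVc Second stage: sorting each sector

We treat each sector separately, as long as one of its contacts of $D$ is missing.

If the sector consists of several pieces, a crossing move exists, since the sector is connected in $P\cup D$. We make such a move.

If it is a single piece, we read it from one of its rims. Let $\{u,a\}$ be its first contact in $R$, where $u$ is the bottom face of the initial segment $Y$. Let $\{u,z\}$ be the contact of $D$ at $u$.

The face $z$ is not in $Y$, because the other faces of $Y$ are a rim or already have their contacts of $D$. It is not $a$, because $R\cap D=\emptyset$. It is not free, because it is not a rim. So $z$ belongs to a second contact of $R$, further down.

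The two contacts divide the piece as $YJZ$, and $z$ is either the bottom face of $J$ or the top face of $Z$. So adding $\{u,z\}$ is a turn or a lift, and we make this local move.

Each sector needs fewer than $\ell$ moves. No face dies in a local move, so every born face dies in a crossing move.

### IVd Random directions and clocks

Give each crossing move an independent uniform direction. The direction of a local move is imposed, and its two ports may die in different rounds. We choose the rounds of the second stage so as to hide this asymmetry. We use the known device of random gaps on widely separated scales.

Each sector draws an independent *clock* as follows. Take $r$ uniform in $\{1,\ldots,\ell^2\}$. Given $r$, take independently $\gamma_0$ uniform in $\{1,\ldots,\ell^{\ell^2+\ell+1}\}$ and $\gamma_i$ uniform in $\{1,\ldots,\ell^{r+i}\}$ for $1\le i\le\ell$. The $i$-th move of the sector is made in round
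$$\tau_i=\gamma_0+\gamma_1+\cdots+\gamma_i$$
of the second stage. There are $2^{O(\ell^2\log\ell)}=n^{o(1)}$ rounds. In both stages the moves of a round use different pieces, so (a) holds.

Let $1\le i<j\le\ell$, and consider the pair $(\tau_i,\tau_j-\tau_i)$. We modify it three times, each time changing its law by $O(1/\ell)$ in total variation.

1. Replace $\tau_i$ by $\gamma_0$. The shift $\tau_i-\gamma_0$ is independent of $\gamma_0$ and is at most $2/\ell$ times its range.
2. Replace $\tau_j-\tau_i$ by $\gamma_j$. Given $r$, the shift is independent of $\gamma_j$ and is at most $2/\ell$ times its range.
3. Replace the exponent $r+j$ in the range of $\gamma_j$ by $r$. The shift $j$ is at most $1/\ell$ times the range of $r$.

The final law depends on neither $i$ nor $j$. This proves that all pairs $(\tau_i,\tau_j)$ with $i<j$ have the same law, up to $O(1/\ell)$.

### IVe Choice of the bridges

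The *label* of a born face consists of its round of birth, its round of death, and its role (entry or exit) on each occasion. The *opposite* $\lambda^*$ of a label $\lambda$ has the same rounds and both roles reversed. There are $n^{o(1)}$ labels. Let $N_\lambda$ be the number of faces with label $\lambda$.

A face born in a crossing move has two independent uniform roles, so it gets labels $\lambda$ and $\lambda^*$ with equal probability.

The two faces born in a local move have opposite roles at birth and uniform roles at death. By IVd, their pairs of rounds have the same law up to $O(1/\ell)$. Hence
$$\sum_\lambda|\mathbb EN_\lambda-\mathbb EN_{\lambda^*}|=O(n/\ell).$$

Each $N_\lambda$ is a function of $O(n)$ independent directions and clocks, and changing one of them alters it by at most $2\ell$. By the Efron–Stein inequality its variance is $O(n\ell^2)$. So we can fix directions and clocks such that
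$$\sum_\lambda|N_\lambda-N_{\lambda^*}|=O(n/\ell)+n^{1/2+o(1)}=O(n/\ell).$$

We now add bridges greedily, as in the construction of graphs of large girth by Erdős and Sachs [10]. As long as possible, join two unpaired born faces which have opposite labels and are at distance more than $h$ in the current graph $G$. Conditions (b) and (c) hold.

Degrees in $G$ are at most 4, so at most $4^{h+1}$ faces lie within distance $h$ of a given face. When the process stops, the labels $\lambda$ and $\lambda^*$ therefore keep at most $|N_\lambda-N_{\lambda^*}|+2\cdot4^{h+1}$ unpaired faces. The other ports without a bridge are faces which were free in $R$ or were freed by a cut. So the defect is $O(n/\ell)$.

Finally, each contact of $R$ gives birth to at most one face, and a bridge uses two born faces. Hence $|T|\le n/2$. This proves (6).

## V From a plan to flips

Consider any plan, with defect $\delta$. Let $T_0$ be the set of its bridges whose faces are free in $R$, and assume that $R\cup T_0$ is a layout. This section proves
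$$W(R\cup T_0,\,D)\le|R|+|T|+O(n/\ell+\delta).\tag{7}$$

A bridge is regarded as a contact which exists from the birth of its faces, or from the start, until their death. We shall discard $O(n/\ell)$ bridges. This raises the defect by $O(n/\ell)$, and by (2) it changes the left side of (7) by $O(n/\ell)$.

### Va Chains and steps

In a given round, each bridge which is born or dies leads from the exit of a move to the entry of a move. So the moves of the round form directed paths and directed cycles. By (c), a directed cycle has more than $h/4\ge\ell$ moves.

By discarding $O(n/\ell)$ bridges in all, we can therefore make every component, in every round, a directed path of at most $\ell$ moves. Call it a *chain*. It traces a path of $G$ with at most $4\ell$ faces.

A chain is within distance $h$ of at most $4\ell\cdot4^{h+1}$ chains of its round. So the chains of a round can be coloured with $n^{o(1)}$ colours, in such a way that chains of one colour are at distance more than $h$ from each other. We perform the colour classes one after another, and call each of them a *step*. There are $n^{o(1)}$ steps.

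At any time, the *state* is the union of the frame and the existing bridges. It is a set of disjoint contacts. Its *components* are those of its union with $P$.

### Vb Making all states layouts with short pieces

Put $\Lambda=\lfloor\ell^{5/4}\rfloor$. Discard each bridge independently with probability $1/\ell$.

We then test at most $4n$ pieces of frames. These are the pieces of $R$, tested at the start, and after each step the pieces which contain a face of one of its moves. A piece *fails* if its component in the state at that time has more than $\Lambda$ bridges.

By (a) and (c), any cycle in a state has more than $h/(10\ell^2)>\Lambda$ bridges. If a piece fails, the first $\lfloor\Lambda/2\rfloor$ bridges on one of its two sides have all survived the random choice. This has probability at most $2(1-1/\ell)^{\lfloor\Lambda/2\rfloor}=O(1/\ell)$.

For each failed piece, discard the at most two bridges which touch it at the time of its test. The expected number of discarded bridges is $O(n/\ell)$, and we fix an outcome achieving this.

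Suppose that some state still has a component $C$ with more than $\Lambda$ bridges. Consider the last time at which a contact of $C$ appeared, possibly the start. At that time all of $C$ was present, and it met a tested piece $Q$. So $Q$ failed, and the bridges touching it were discarded. But $C$ is connected, meets $Q$ and contains bridges, so one of its bridges touches $Q$. This is a contradiction.

Hence every state is a layout, and each of its pieces has at most $10\ell^2(\Lambda+1)<h/2$ edges.

### Vc Each step is a set of routes

The new discards break the chains into *fragments*. Each fragment starts at a port without a bridge, so there are $O(n/\ell+\delta)$ fragments in the whole plan.

Along a fragment, contacts removed by the step alternate with contacts added by it. If the first or the last contact is an added one, set it aside. By (2), it can be added afterwards at cost $O(1)$.

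What remains, if anything, is a route of at most $2\ell$ gates. Each local move is a turn or a lift. Each other removed contact is a plain gate, whose entry is the face met first.

We check that the gates of a step lie on distinct pieces of the state $F$ which precedes it. Otherwise some piece contains removed contacts $e$ and $e'$ of two different gates, with no removed contact between them. Let $\pi$ be the path between them in this piece, from a face $v$ of $e$ to a face $v'$ of $e'$.

Since $\pi$ has fewer than $h/2$ edges, $e$ and $e'$ belong to the same chain. Let $\Gamma$ be the part of this chain between $v$ and $v'$. Each edge of $\Gamma$ is either absent from $F$ or removed by the step, so $\Gamma$ and $\pi$ share no edge. Together they form a closed trail of length less than $h$. By (c), it contains no bridge.

As $\Gamma$ has no bridge, $v$ and $v'$ belong to the same move. As $e$ and $e'$ belong to different gates, this move is crossing, and $v$ and $v'$ lie on its two sides. So they are in different pieces of the frame. But $\pi$ has no bridge, so it joins them inside one piece of the frame. This is a contradiction.

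Thus (4) applies to every step, with $k=2\ell$. The weights of all routes add up to at most $|R|+|T|$. The terms $O(m)$, the contacts set aside and the cuts cost $O(n/\ell+\delta)$. The terms $2^{O(\ell^2)}\log n$ add up to $n^{o(1)}$. The last state is $D$. The triangle inequality now proves (7).

## VI Random stacks: $n+o(n)$ flips

Let $S$ be a uniform stack. Take $R=\emptyset$, and let a single round add all the contacts of $D$. These moves are crossing in any order, so (a) holds.

The multigraph $c(S)\cup D$ is a union of paths and cycles. Orient each of them, which directs the moves. Let $T=T_0$ consist of the contacts of $S$ which touch no rim and lie on no cycle of length at most $h$ in $P\cup D\cup c(S)$. Then (b) and (c) hold.

A cycle of length at most $h$ with $i\ge1$ contacts of $S$ is determined by the first face, the direction and the length of each of its $i$ paths in $P\cup D$. This leaves at most $(2n)^i4^h$ possibilities. The probability that $i$ given disjoint contacts all belong to $c(S)$ is at most
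$$\frac{2^{n-i}(n-i)!}{2^nn!}\le\bigl(2(n-h)\bigr)^{-i}.$$
So the expected number of such cycles, summed over $i$, is $n^{o(1)}$.

Hence both $|c(S)\setminus T|$ and the defect have expectation $O(n/\ell)$. By (2) and (7),
$$\mathbb E\,g(S)\le 2+\mathbb E\bigl[W(c(S),T)+W(T,D)+W(D,c(I_n))\bigr]\le n+O(n/\ell).$$

## VII Results

Let $S$ be any stack. If it shares a contact with $I_n$, the two pancakes concerned can be glued into one, which reduces $n$. So we may assume that it shares none. The plan given by (6) has $T_0=\emptyset$, $|R|<n$ and $|T|\le n/2$. By (2) and (7),
$$g(S)\le 2+W(c(S),R)+W(R,D)+W(D,c(I_n))\le\frac{3n}2+O(n/\ell).$$
Together with the lower bound on $g(-I_n)$ from [5], this proves that for $n>1$
$$\left\lceil\frac{3n}2\right\rceil+1\;\le\;g(-I_n)\;\le\;g(n)\;\le\;\frac{3n}2+O\!\left(\frac n{(\log n)^{1/4}}\right).$$

An unburnt stack can be sorted by giving its pancakes arbitrary burnt sides. Hence
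$$f(n)\le\frac{3n}2+O\!\left(\frac n{(\log n)^{1/4}}\right).$$

By section VI, the average number of flips needed by a burnt stack is at most $n+O(n/(\log n)^{1/4})$. Choosing the burnt sides at random gives the same bound for unburnt stacks. Both averages are at least $n-O(1)$ by [5], so both are asymptotic to $n$. This confirms the leading term of Cibulka's conjecture.

These bounds are asymptotic, and the constants have not been optimized. We have not proved that $g(n)-g(-I_n)$ is bounded, nor reached the error term $n/\log n$ conjectured for the average. We do not claim that $3/2$ is the right coefficient for $f(n)$.
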